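# Two-bridge knots generate a free retract of the equivariant concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equivariant concordance group of strongly invertible knots, smooth or topological, surjects onto a free group of infinite rank. The directed two-bridge knots, one from each inverse pair, are a basis of a free subgroup, and this subgroup is a retract. This proves a conjecture of Alfieri and Boyle, classifies all equivariant sums of two-bridge knots up to equivariant concordance, and shows that every countable group is a quotient of the equivariant concordance group. The cobordism group of theta-curves and the concordance groups of string links with at least two strands also surject onto a free group of infinite rank.

## 1. Introduction

A *strong inversion* of a knot $K\subset S^3$ is an orientation-preserving involution of $S^3$ that preserves $K$ and reverses its orientation. The knot cuts the axis into two half-axes. A *direction* is a choice of an oriented half-axis $h$; we call the other one $h'$.

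Directed strongly invertible knots, modulo equivariant concordance, form Sakuma's group $\widetilde{\mathcal C}$ under equivariant connected sum $\#$ [Sak]. The inverse $-K$ is the mirror image with the orientation of $h$ reversed. A concordance may be invariant under any involution of $S^3\times[0,1]$ extending the given ones. Our results hold both smoothly and topologically. In the topological category the annulus is locally flat and the involution is locally linear on the pair.

### Previous results

Homomorphisms from $\widetilde{\mathcal C}$ to abelian groups were constructed by Sakuma [Sak], Boyle–Issa [BI], Alfieri–Boyle [AB] and Miller–Powell [MP]. Di Prisa's equivariant algebraic concordance homomorphism $\Phi$ [D2] lifts the last two. Dai–Mallick–Stoffregen [DMS] constructed smooth invariants from knot Floer homology.

Alfieri and Boyle [AB, §1] conjectured that $\widetilde{\mathcal C}$ is non-abelian and contains $\mathbb Z*\mathbb Z$. Di Prisa [D1] proved that it is non-abelian, and Di Prisa and Framba [DF2] proved that it is not solvable. They also proved that each two-bridge knot has infinite order [DF1]. To my knowledge, neither a non-abelian free subgroup nor a non-abelian free quotient was known.

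### New results

A *directed two-bridge knot* is a nontrivial two-bridge knot with any strong inversion and any direction, taken up to equivariant isotopy. Such a knot never equals its inverse (Lemma 5.1). Let $\mathcal B$ contain one knot from each pair $\{K,-K\}$, and let $F(\mathcal B)$ be the free group on this infinite set.

**Theorem A.** *There is a homomorphism $\widetilde{\mathcal C}\to F(\mathcal B)$ that sends the class of each $K\in\mathcal B$ to the generator $K$. Hence $\widetilde{\mathcal C}\cong N\rtimes F(\mathcal B)$, where $N$ is the kernel.*

**Corollary B.**

1. *The Alfieri–Boyle conjecture holds. For example, the right-handed trefoil with its two choices of half-axis generates $\mathbb Z*\mathbb Z$.*
2. *A sum $K_1\#\cdots\#K_n$ of directed two-bridge knots is equivariantly slice, smoothly or topologically, if and only if the list $K_1,\dots,K_n$ can be emptied by repeatedly deleting adjacent pairs $K,-K$.*
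3. *Every countable group is a quotient of $\widetilde{\mathcal C}$. The same holds for every subgroup containing $[\widetilde{\mathcal C},\widetilde{\mathcal C}]$, such as the subgroup of slice knots in $\ker\Phi$.*

*Proof.* The two trefoils have invariants $(\pm\frac13,0)$ and $(0,\pm\frac13)$ in Lemma 5.1, so they are neither equal nor inverse. This gives (1), and (2) is immediate. In (3), the image of the subgroup is a subgroup of $F(\mathcal B)$ containing the commutator subgroup, so it is free of infinite rank. ∎

Let $\Theta$ be Taniyama's cobordism group of theta-curves [Ta], let $\mathcal C(n)$ be the concordance group of $n$-strand string links, and let $\mathcal P(n)$ be the pure braid group. The groups $\Theta$ and $\mathcal C(n)/\langle\langle\mathcal P(n)\rangle\rangle$, $n\ge 2$, were shown to be non-solvable in [DF2].

**Theorem C.** *The quotient theta-curves of the knots in $\mathcal B$ freely generate a retract of $\Theta$. For every $n\ge2$, the group $\mathcal C(n)/\langle\langle\mathcal P(n)\rangle\rangle$ surjects onto a free group of infinite rank.*

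The retractions come from an existence theorem, and we do not determine their kernels.

### Method

The lift of the axis to the double branched cover gives an outer automorphism of a completed free group. The determinant of its Fox Jacobian is a ratio of two Alexander polynomials. Counting irreducible factors of such ratios is a known way to obtain *abelian* quotients; see [KLW, CFK, Sas]. Non-commutative versions are studied in [Sas, NSS].

We evaluate the Jacobian on generic $n\times n$ matrices, in the spirit of [HKV]. The automorphisms then move the irreducible factors. The main new step, Proposition 3.4, shows that suitable factors have *trivial stabilizer* as $n\to\infty$. Counting factors therefore gives a cocycle with values in a free module over the group ring. The Dicks–Dunwoody theorem converts this cocycle into a free product decomposition.

## 2. Derivations and free factors

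A *derivation* from a group $G$ to a left $G$-module is a map satisfying $\delta(gg')=\delta(g)+g\delta(g')$. Two functions are *almost equal* if they differ at finitely many points. The following theorem requires no finiteness assumption on $G$.

**Almost Stability Theorem** [DD, Theorem III.8.5]. *Let $E$ be a $G$-set with finite stabilizers and $B$ a nonempty set with trivial action. Every $G$-stable almost equality class of functions $E\to B$ is the vertex set of a $G$-tree with finite edge stabilizers.*

We need a variant of the results on splitting augmentation ideals in [DD, Chapter IV].

**Lemma 2.1.** *Let $G$ be torsion-free, and let $g_i\in G$ for $i\in I$. Suppose that $\delta:G\to\bigoplus_{i\in I}\mathbb ZG\,\varepsilon_i$ is a derivation with $\delta(g_i)=\varepsilon_i$. Then the $g_i$ are a free basis of a free factor of $G$.*

*Proof.* Let $H=\langle g_i\rangle$. Identify $s\varepsilon_i$ with the edge from $s$ to $sg_i$ in the Cayley graph of $H$. The value of $\delta$ on a word is then the 1-chain traced out by that word. A nontrivial relation would give an embedded loop based at $1$. Its chain is nonzero, contradicting $\delta(1)=0$. So $H$ is free on the $g_i$.

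Let $\sigma$ be the $\mathbb ZG$-linear map with $\sigma(\varepsilon_i)=g_i-1$, and put
$$\partial(g)=g-1-\sigma\delta(g)\in\mathbb ZG.$$
This derivation vanishes on $H$. Conversely, if $\partial(g)=0$, then $g-1\in\sum_i\mathbb ZG(g_i-1)$. Thus $g-1$ maps to zero in $\mathbb Z[G/H]$, and $g\in H$.

Define $f:G\to\mathbb Z$ by letting $f(s)$ be the coefficient of $1$ in $\partial(s^{-1})$. The derivation rule shows that $f(g^{-1}s)-f(s)$ is the coefficient of $s$ in $\partial(g)$. That is, $gf-f=\partial(g)$.

So the almost equality class of $f$ is $G$-stable, and the stabilizer of $f$ is $H$. By the Almost Stability Theorem, $H$ is a vertex stabilizer of a $G$-tree with finite, hence trivial, edge stabilizers. By Bass–Serre theory it is a free factor. ∎

## 3. A criterion for free factors

### 3.1 Automorphisms

Fix $r\ge2$. Let $L=\bigoplus_{d\ge1}L_d$ be the free Lie algebra over $\mathbb Q$ on $X_1,\dots,X_r$. Let $\widehat L$ be its closure in $A=\mathbb Q\langle\langle X_1,\dots,X_r\rangle\rangle$. The group $\widehat F=\exp\widehat L$ is the Malcev completion of the free group $F$ on the elements $x_j=e^{X_j}$.

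Let $\mathrm{IA}$ be the group of continuous automorphisms $g$ of $A$ with $gX_j\in X_j+\widehat L_{\ge2}$. Let $\mathrm{Inn}$ be the normal subgroup of conjugations by elements of $\widehat F$.

Each $g\ne1$ has a *leading term*. This is the nonzero Lie algebra derivation $D$, of some degree $d\ge1$, such that
$$gX_j=X_j+DX_j+\text{higher terms},\qquad DX_j\in L_{d+1}.$$
We call $D$ *inner* if $D=\operatorname{ad}W$ for some $W\in L_d$.

**Lemma 3.1.** *Every nontrivial coset of $\mathrm{Inn}$ in $\mathrm{IA}$ contains an element whose leading term is not inner. The group $\mathrm{IA}/\mathrm{Inn}$ is torsion-free.*

*Proof.* If the leading term of $g$ is $\operatorname{ad}W$, multiplying by $\exp(-\operatorname{ad}W)$ removes it. If repeating this never produces a non-inner leading term, the product of the conjugating elements converges and $g$ is inner.

If $g$ has non-inner leading term $D$, then $g^k$ has leading term $kD$ for $k\ne0$. A nontrivial inner automorphism has an inner leading term, so $g^k\notin\mathrm{Inn}$. ∎

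### 3.2 Determinants

Let $\mathcal O_n$ be the ring of formal power series over $\mathbb C$ in the entries of $r$ generic $n\times n$ matrices $\mathbf X_1,\dots,\mathbf X_r$. It is a unique factorization domain. The *order* of a nonzero series is the degree of its lowest homogeneous part.

For a square matrix $M$ over $\mathbb C\langle\langle X_1,\dots,X_r\rangle\rangle$, let $\det_nM\in\mathcal O_n$ be the determinant of the block matrix obtained by substituting $\mathbf X_j$ for $X_j$. The group $\mathrm{IA}$ acts on $\mathcal O_n$ by substitution. It preserves orders and satisfies $g(\det_nM)=\det_n(gM)$. The subgroup $\mathrm{Inn}$ fixes every $\det_nM$.

Put $\Omega=\operatorname{Hom}(L_1,\mathbb C)$. For $\gamma\in\widehat F$, let $[\gamma]\in L_1$ be its linear term. Each $\omega\in\Omega$ gives a character $\chi_\omega(\gamma)=e^{\omega[\gamma]}$.

Let $M$ be a square matrix over the group ring $\mathbb Q\widehat F$. Define $M^\omega$ by replacing every $\gamma$ with $\chi_\omega(\gamma)\gamma$, and set
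$$\Delta_M(\omega)=\det\chi_\omega(M).$$
This is an *exponential polynomial*, by which we mean a finite sum $\sum_{\xi\in L_1}b_\xi e^{\omega(\xi)}$. Its coefficients $b_\xi$ are rational. The series $\det_1M^\omega$ is the Taylor series of $\Delta_M$ at $\omega$. For $g\in\mathrm{IA}$ we have $(gM)^\omega=g(M^\omega)$.

**Lemma 3.2.** *Let $M,N$ be square matrices over $\mathbb Q\widehat F$. If $\det_nM=\det_nN$, then $\det_nM^\omega=\det_nN^\omega$ for every $\omega$.*

*Proof.* Expanding the determinants gives a finite sum
$$\det\nolimits_nM^\omega-\det\nolimits_nN^\omega=\sum_\xi R_\xi e^{\omega(\xi)},$$
with $R_\xi\in\mathcal O_n$ independent of $\omega$.

In the hypothesis, replace $\mathbf X_j$ by $\mathbf X_j+t_j\mathrm{Id}$, where the $t_j$ are formal variables. Lie polynomials of degree at least two do not change. So the matrix of $\gamma$ is multiplied by $e^{t[\gamma]}$, and we obtain $\sum R_\xi e^{t(\xi)}=0$. Distinct exponentials are linearly independent, so every $R_\xi$ is zero. ∎

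The augmentation ideal of $A$ is a free left module on the $x_j-1$. Define the row vector $d\gamma\in A^r$ by
$$\gamma-1=\sum_j(d\gamma)_j(x_j-1).$$
Then $d(\gamma\gamma')=d\gamma+\gamma\,d\gamma'$. The *Fox Jacobian* $J(g)$ has rows $d(gx_j)$ and satisfies $J(gg')=g(J(g'))\,J(g)$.

Call $g\in\mathrm{IA}$ *rational* if there are square matrices $M,N$ over $\mathbb Q\widehat F$, with $\Delta_M$ and $\Delta_N$ not identically zero, such that
$$\det\nolimits_nJ(g)=\frac{\det_nM}{\det_nN}\qquad\text{for all }n.$$
We then say that $(M,N)$ *presents* $g$.

If $(M',N')$ presents $g'$, then
$$(M\oplus gM',\,N\oplus gN')\ \text{ presents }gg'.\tag{1}$$
Also, $(g^{-1}N,g^{-1}M)$ presents $g^{-1}$. So the rational automorphisms form a group.

This group contains $\mathrm{Inn}$. Indeed, conjugation by $\gamma$ has Jacobian $\gamma(\mathrm{Id}-\mathbf u\mathbf v)$, where $\mathbf u$ is the column $(x_j-1)$ and $\mathbf v=\gamma^{-1}d\gamma$. Since $1-\mathbf v\mathbf u=\gamma^{-1}$, Sylvester's determinant identity shows that it is presented by the $1\times1$ matrices $(\gamma^{r-1},1)$.

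### 3.3 The criterion

Let $\Gamma$ be a group of rational automorphisms containing $\mathrm{Inn}$. Identify $L_2$ with $\Lambda^2L_1$. Call $\ell\in L_1\otimes\mathbb C=\Omega^*$ *generic for $\Gamma$* if the following hold.

- **(G1)** The coordinates of $\ell$ are linearly independent over $\overline{\mathbb Q}$.
- **(G2)** If an element of $\Gamma$ has leading term $D$ of degree one and $\ell\wedge D\ell=0$, then $D$ is inner.

**Theorem 3.3.** *For $i\in I$, let $g_i\in\Gamma$ be presented by $(M_i,N_i)$. Suppose there are points $\omega_i\in\Omega$ such that:*

- *(a) $\Delta_{M_i}(\omega_i)=0$, and the differential of $\Delta_{M_i}$ at $\omega_i$ is generic for $\Gamma$;*
- *(b) $\Delta_{M_k}(\omega_i)\ne0$ for $k\ne i$, and $\Delta_{N_k}(\omega_i)\ne0$ for all $k$;*
- *(c) every nonzero exponential polynomial with rational coefficients vanishes at only finitely many $\omega_i$.*

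*Then the $g_i$ are a free basis of a free factor of $\Gamma/\mathrm{Inn}$.*

The proof rests on the following rigidity statement.

**Proposition 3.4.** *Suppose that $\Delta_M(\omega)=0$ and that the differential $\ell$ of $\Delta_M$ at $\omega$ is generic for $\Gamma$. Put $P_n=\det_nM^\omega$.*

1. *$P_n$ is a prime of $\mathcal O_n$ of order $n$.*
2. *If $g\in\Gamma\setminus\mathrm{Inn}$, then $gP_n$ and $P_n$ are non-associate for all sufficiently large $n$.*

*Proof.* (1) Since $\ell\ne0$, the constant term of $M^\omega$ has corank one. Multiplying by constant invertible matrices, we may assume it is $\operatorname{diag}(0,1,\dots,1)$. The linear term of the upper left entry is then a nonzero multiple of $\ell$.

The lowest homogeneous part of $P_n$ is therefore a nonzero multiple of $\det\ell(\mathbf X)$. This is the determinant of a generic matrix, so it is irreducible of degree $n$. Hence $P_n$ is irreducible, and so prime.

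(2) By Lemma 3.1, we may assume that the leading term $D$ of $g$ is not inner. Let $d$ be its degree and put $U=D\ell\in L_{d+1}\otimes\mathbb C$. Suppose that $P_n$ divides $gP_n$ for infinitely many $n$. We show that $D$ is inner, a contradiction.

*Step 1: for these $n$, we have $\operatorname{tr}(\ell^kU)=0$ on $n\times n$ matrices for all $k\ge0$.*

The series $gP_n-P_n$ has no terms of degree below $n+d$. Up to a nonzero constant, its part of degree $n+d$ is
$$\operatorname{tr}\big(\operatorname{adj}(\ell(\mathbf X))\,U(\mathbf X)\big).$$
This polynomial is therefore divisible by $\det\ell(\mathbf X)$.

Evaluate at complex matrices for which $\ell(\mathbf X)$ is diagonal with distinct entries. Adding scalar matrices to the $\mathbf X_j$ does not change $U(\mathbf X)$, and it can make any chosen diagonal entry of $\ell(\mathbf X)$ zero. The adjugate is then a nonzero multiple of the corresponding diagonal matrix unit.

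So every diagonal entry of $U(\mathbf X)$ vanishes, and $\operatorname{tr}(\ell^kU)=0$. Conjugation and density give this identity for all matrices.

*Step 2: $U=[\ell,W]$ for some $W\in L_d\otimes\mathbb C$.* (Compare [AKKN, Appendix A].)

Choose a basis of $L_1\otimes\mathbb C$ containing $\ell$, and use it as an alphabet. Moving initial letters $\ell$ to the ends of words, write
$$U=[\ell,W']+\sum_w b_ww.$$
Here $W'$ is an associative polynomial of degree $d$. Each $w$ has length $d+1$, and either equals $\ell^{d+1}$ or does not begin with $\ell$.

The cyclic words $\ell^{d+1}w$ are pairwise distinct. Indeed, unless $w=\ell^{d+1}$, the word $w$ consists of the $d+1$ letters following the unique longest run of $\ell$.

Traces of distinct cyclic words of length $m$ are linearly independent on $n\times n$ matrices when $n\ge m$. To isolate $z_1\cdots z_m$, send each letter $z$ to $\sum_{j:\,z_j=z}E_{j,j+1}$, with indices modulo $m$. Among words of length $m$, exactly the rotations of the given word then have nonzero trace.

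Step 1 with $k=d+1$ now gives $b_w=0$ for all $w$. By the Poincaré–Birkhoff–Witt theorem, $L$ is a graded direct summand of its enveloping algebra under the adjoint action. Projecting $U=[\ell,W']$ to this summand gives $W$.

*Step 3: $D$ is inner.*

If $d=1$, Step 2 gives $\ell\wedge D\ell=0$, and (G2) applies.

Suppose $d\ge2$. Let $Z\subset\mathbb P(L_1\otimes\mathbb C)$ be the smallest closed subvariety defined over $\overline{\mathbb Q}$ that contains $[\ell]$. It is irreducible, and by (G1) it lies in no hyperplane.

The centralizer in $L\otimes\mathbb C$ of a nonzero linear element $z$ is $\mathbb Cz$. So $\operatorname{ad}z$ is injective on $L_d\otimes\mathbb C$ for *every* nonzero linear $z$. The condition $Dz\in[z,L_d\otimes\mathbb C]$ is therefore a closed rank condition, defined over $\mathbb Q$. It holds at $\ell$, hence on all of $Z$.

By Cramer's rule, the unique solution $W(z)$ of $Dz=[z,W(z)]$ is a regular function on $Z$. Since $Z$ is irreducible and projective, this function is a constant $W$. Since $Z$ spans, $D=-\operatorname{ad}W$. Finally, $W$ is rational because it is the unique solution of a rational linear system. ∎

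*Proof of Theorem 3.3.* Put $G=\Gamma/\mathrm{Inn}$ and $P_{i,n}=\det_nM_i^{\omega_i}$. For $s\in G$, the series $sP_{i,n}$ is a well-defined prime of order $n$.

Let $M$ be any square matrix over $\mathbb Q\widehat F$ with $\Delta_M\not\equiv0$. Let $o_i(M)$ be the order of vanishing of $\Delta_M$ at $\omega_i$. On scalar matrices, $\det_nM^{\omega_i}$ restricts to $(\det_1M^{\omega_i})^n$. So it is nonzero and has order at most $n\,o_i(M)$. It therefore has at most $o_i(M)$ prime factors of order $n$, counted with multiplicity.

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers, and define
$$m(s,i;M)=\lim_{n\to\mathcal U}\ \big(\text{exponent of }sP_{i,n}\text{ in }\det\nolimits_nM^{\omega_i}\big).$$
The sequence is bounded, so the limit is a nonnegative integer.

By Proposition 3.4(2), finitely many distinct elements $s\in G$ give pairwise non-associate primes for all large $n$. Hence
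$$\sum_{s\in G}m(s,i;M)\le o_i(M).\tag{2}$$
Together with (c), this shows that
$$\operatorname{div}M=\sum_{i,s}m(s,i;M)\,s\varepsilon_i$$
is a finite sum, and so lies in $\bigoplus_i\mathbb ZG\,\varepsilon_i$.

The map $\operatorname{div}$ is additive under block sums and satisfies $\operatorname{div}(gM)=g\operatorname{div}M$. By Lemma 3.2, it depends only on the sequence $(\det_nM)_n$. Thus, if $(M,N)$ presents $g$, the element
$$\delta(g)=\operatorname{div}M-\operatorname{div}N$$
does not depend on the presentation.

By (1), $\delta$ is a derivation. It vanishes on $\mathrm{Inn}$, because $\Delta_{\gamma^{r-1}}$ has no zeros. So it descends to $G$.

Conditions (a) and (b), with inequality (2), give $\operatorname{div}M_i=\varepsilon_i$ and $\operatorname{div}N_i=0$. Hence $\delta(g_i)=\varepsilon_i$. Lemmas 3.1 and 2.1 finish the proof. ∎

## 4. From knots to rational automorphisms

From now on $r=3$. Write
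$$F=\langle x_1,x_2,x_3,x_4\mid x_1x_2x_3x_4=1\rangle,\qquad\mu_a=[x_a]\in L_1.$$
Evaluation on the $\mu_a$ identifies $\Omega$ with $\{c\in\mathbb C^4:\sum c_a=0\}$. Let $\Gamma$ be the group of rational automorphisms that send each of $x_1,\dots,x_4$ to a conjugate of itself in $\widehat F$.

### 4.1 The construction

Let $\theta\subset S^3$ be a theta-curve with edges $h,h',k$, all running from a vertex $o_-$ to a vertex $o_+$. A directed strongly invertible knot gives such a curve: take the quotient of the knot together with its axis, and let $o_-$ be the initial point of $h$. Equivariant connected sum becomes vertex sum.

Write $V=H_1(S^3\setminus\theta;\mathbb Z/2)=\{1,\alpha,\beta,\tau\}$, where $\alpha,\beta,\tau$ are the meridians of $h,h',k$. Let $Y$ be the associated branched $V$-cover. It is obtained by taking the double cover branched along $h\cup h'$, and then the double cover branched along the preimage of $k$. Both branch sets are knots, so $Y$ is a $\mathbb Z/2$-homology sphere.

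If $\theta$ comes from $K$, then $Y$ is the double branched cover of $K$, with deck transformation $\tau$.

The preimage $T\subset Y$ of $h\cup h'$ is a graph with two vertices, again called $o_\pm$. It has edges $e_1,e_2$ over $h$ and $e_3,e_4$ over $h'$. The fixed circles of $\alpha$ and $\beta$ are
$$\tilde h=e_1-e_2,\qquad\tilde h'=e_3-e_4.$$
Put $\pi_\theta=\pi_1(Y\setminus T)$.

We now mark the links of the vertices. Fix an oriented sphere with three points labelled $h,h',k$. Its branched $V$-cover is a sphere. Number the points over $h$ by $1,2$ and those over $h'$ by $3,4$. Remove these four points to obtain a surface $S$, and identify $\pi_1S$ with $F$ so that $x_a$ encircles point $a$.

Coorient the links of $o_\pm$ in $(S^3,\theta)$ in the direction of the edges. Each link has a label- and orientation-preserving identification with the fixed sphere. It is unique up to isotopy, because there are only three marked points. Of its four lifts, exactly one sends point $a$ to $e_a$ for every $a$.

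We obtain maps $\iota_\pm:S\to Y\setminus T$, well defined up to homotopy. Renumbering the edges composes both maps with the same deck transformation.

By Alexander duality, $\iota_\pm$ are rational homology equivalences. Stallings' theorem [St] says that a group homomorphism which is bijective on $H_1(-;\mathbb Q)$ and surjective on $H_2(-;\mathbb Q)$ induces an isomorphism of Malcev completions. After choosing paths to a base point, we can therefore define an automorphism
$$g_\theta=\iota_-^{-1}\iota_+$$
of $\widehat F$.

The elements $x_a^\pm=\iota_\pm(x_a)$ are conjugate in $\pi_\theta$, since both are positive meridians of $e_a$. So $g_\theta$ lies in $\mathrm{IA}$ and sends each $x_a$ to a conjugate. Its class modulo $\mathrm{Inn}$ is independent of all choices.

### 4.2 Rationality

This is the usual Fox calculus argument for homology cylinders; compare [KLW, Sas].

The space $Y\setminus T$ is homotopy equivalent to a finite 2-complex of Euler characteristic $-2$. So $\pi_\theta$ has a presentation with generators $y_1,\dots,y_m$ and $m-3$ relators. Add the six generators $x_a^\pm$, $a\le3$, and six relators defining them.

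The Fox matrix is then $(B_-\mid B\mid B_+)$. It has $m+3$ rows, and its blocks correspond to the generators $x^-,y,x^+$. Map its entries to $\mathbb Q\widehat F$ using $\iota_-^{-1}$, and define square matrices
$$M_+=(B_-\mid B),\qquad M_-=(B\mid B_+).$$

Applying $d$ to the relators gives $B_-+B\,dy+B_+J(g_\theta)=0$. Equivalently,
$$M_+=M_-\begin{pmatrix}-dy&\mathrm{Id}\\-J(g_\theta)&0\end{pmatrix}.$$
After changing the sign of one row of $M_+$ if necessary, we have $\det_nM_+=\det_nM_-\cdot\det_nJ(g_\theta)$ for all $n$.

Write $\Delta^\pm=\Delta_{M_\pm}$. For a character $\chi$ of $\pi_\theta$ with values in the units of a commutative ring, a *$\chi$-cocycle* is a map $f$ to that ring satisfying $f(\gamma\gamma')=f(\gamma)+\chi(\gamma)f(\gamma')$. Fox calculus gives
$$\ker\chi(M_\pm)=\{\chi\text{-cocycles vanishing on all }x_a^\pm\}.\tag{3}$$
For the trivial complex character this space is zero, because the meridians generate rational homology. So $\Delta^\pm(0)\ne0$. Thus $(M_+,M_-)$ presents $g_\theta$, and $g_\theta\in\Gamma$.

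### 4.3 Invariance

**Proposition 4.1.** *The assignment $\theta\mapsto g_\theta$ defines homomorphisms $\widetilde{\mathcal C}\to\Gamma/\mathrm{Inn}$ and $\Theta\to\Gamma/\mathrm{Inn}$.*

*Proof.* For a vertex sum, the complement of $T$ is obtained by gluing the two complements along $\iota_+(S)$ and $\iota_-(S)$. So the automorphisms compose.

An equivariant concordance, after taking the quotient, gives a locally flat copy of $\theta\times[0,1]$ that respects the labels. So does a cobordism of theta-curves. Let $\mathcal W$ be the branched $V$-cover. It is obtained from $S^3\times[0,1]$ by taking one or two double covers branched along concordances. Hence it is a $\mathbb Z/2$-homology cobordism.

The manifold $\mathcal W$ contains $T\times[0,1]$. Number the edges at the two ends compatibly. By Alexander–Lefschetz duality, the complement of $T$ at either end includes into $\mathcal W\setminus(T\times[0,1])$ by a rational homology equivalence. By Stallings' theorem, it suffices to show that the two maps $\iota_-$ are homotopic in this complement, and likewise the two maps $\iota_+$.

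In $\mathcal W/V$, cover the arc $o_-\times[0,1]$ by charts modelled on $(\mathbb R^3,\text{three rays})\times(\text{interval})$. Each chart gives a labelled thrice-punctured sphere in the complement of $\theta\times[0,1]$.

Two charts at a common point give two identifications of the local fundamental group with the free group of rank two. They agree on homology, since they preserve oriented meridians. By Nielsen's theorem they differ by an inner automorphism. So the two punctured spheres are homotopic.

Moving along the arc gives a homotopy between the markings at the two ends. Lift it to the $V$-cover. The numbering of the edges is preserved, so the lift joins the two maps $\iota_-$ away from the points over $k$. These maps therefore induce conjugate homomorphisms on $\pi_1S$, and so are homotopic. The same argument applies to $\iota_+$. ∎

## 5. Two-bridge knots

Let $K$ be a directed two-bridge knot. Then $Y$ is a lens space, and $\Pi=\pi_1Y$ is cyclic of odd order greater than one. The map $1+\tau$ on $H_1(Y)$ factors through $H_1(S^3)=0$, so $\tau$ acts as $-1$.

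### 5.1 A complete invariant

Using the linking form of $Y$, put
$$\lambda=\operatorname{lk}(\tilde h,\tilde h),\qquad\lambda'=\operatorname{lk}(\tilde h',\tilde h')\qquad\text{in }\mathbb Q/\mathbb Z.$$

**Lemma 5.1.** *The classes $[\tilde h]$ and $[\tilde h']$ have coprime odd orders $p,p'$, with $pp'=|\Pi|$. The elements $\lambda,\lambda'$ also have orders $p,p'$. The pair $(\lambda,\lambda')$ determines the directed knot $K$, and the pair for $-K$ is $(-\lambda,-\lambda')$. In particular $K\ne-K$.*

*Proof.* A smooth finite group action on a spherical 3-manifold preserves a spherical metric [DL]. So we may write $Y=S^3/\Pi$ with $\Pi\subset SO(4)$, and lift $V$ to a group of isometries fixing a point $b_0$ over $o_-$. Choose a positive orthonormal basis $b_0,b_1,b_2,b_3$ such that $\alpha,\beta,\tau$ are the half-turns fixing $b_0$ together with $b_1,b_2,b_3$, respectively.

Since $\tau=\alpha\beta$ inverts $\Pi$ and $|\Pi|$ is odd, $\Pi=\Pi_\alpha\times\Pi_\beta$, where the factors are the centralizers of $\alpha$ and $\beta$. Their orders $p,p'$ are coprime, because $\Pi$ is cyclic.

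The great circle fixed by $\alpha$ covers $\tilde h$. An element of $\Pi$ preserves this circle exactly when it commutes with $\alpha$. So $[\tilde h]$ generates $\Pi_\alpha$. A generator of $\Pi_\alpha$ rotates the plane $(b_0,b_1)$ by $2\pi/p$ and the plane $(b_2,b_3)$ by $2\pi q/p$. Since the action is free, $q$ is a unit modulo $p$.

In $S^3/\Pi_\alpha$, the image of this circle has self-linking $q/p$, up to the fixed sign convention for linking forms. The full preimage of $\tilde h$ there consists of $p'$ homologous circles. Hence $\lambda=p'q/p$. In the same way, using the planes $(b_0,b_2)$ and $(b_3,b_1)$, we get $\lambda'=pq'/p'$.

Thus $(\lambda,\lambda')$ determines $p$, $p'$, $q\bmod p$ and $q'\bmod p'$. These determine $\Pi$ in the chosen basis. So they determine the oriented manifold $Y$ with $\alpha$, $\beta$ and $o_-$. Taking the quotient by $\tau$ recovers the directed knot.

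Finally, passing to $-K$ reverses the orientation of $Y$, which negates the linking form. ∎

### 5.2 A common zero

Put $u=e^{2\pi i\lambda}$ and $v=e^{2\pi i\lambda'}$. These are roots of unity of coprime odd orders, not both $1$. In particular $u\ne v^{\pm1}$. There is an automorphism of $\mathbb Q(u,v)$ that inverts either one of $u,v$ and fixes the other.

Write $\Delta_K^\pm$ for the functions of §4.2. We study all of them at the single point
$$\omega_0=4\pi i\,(1,-1,1,-1)\in\Omega.$$

**Lemma 5.2.** *Both $\Delta_K^+$ and $\Delta_K^-$ vanish at $\omega_0$ and have nonzero differential there. The kernels of these differentials are the planes*
$$E_K^+=\{uc_1+\bar uc_2+vc_3+\bar vc_4=0\},\qquad E_K^-=\{\bar uc_1+uc_2+\bar vc_3+vc_4=0\}.$$

*Proof.* The character $\psi=\chi_{\omega_0}$ is trivial on meridians. It descends to $H_1(Y)$, where it equals $\exp\big(4\pi i\operatorname{lk}(\,\cdot\,,\tilde h+\tilde h')\big)$.

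Let $\kappa$ be a lift of $k$, running from $o_-$ to $o_+$. Since $\tau$ fixes $\kappa$ and exchanges $e_1,e_2$, we have
$$[e_2-\kappa]=-[e_1-\kappa],\qquad2[e_1-\kappa]=[\tilde h].$$
The same holds for $e_3,e_4,\tilde h'$. Also $\operatorname{lk}(\tilde h,\tilde h')=0$, since these classes have coprime orders. Therefore
$$\big(\psi(e_a-\kappa)\big)_{a=1}^4=(u,\bar u,v,\bar v)=:(\zeta_a)_{a=1}^4.$$
In particular $\psi\ne1$.

Use $\kappa$ to join the base points of the two markings. Then $x_a^-=\gamma_ax_a^+\gamma_a^{-1}$, where $\gamma_a$ represents $e_a-\kappa$ in $Y$. Another choice of path would multiply all the $\psi(\gamma_a)$ by one constant.

A $\psi$-cocycle vanishing on all $x_a^+$ descends to the finite group $\Pi$. It is therefore a multiple of the coboundary $\psi-1$. By (3), $\psi(M_+)$ has one-dimensional kernel, spanned by $\psi-1$. So $\Delta_K^+(\omega_0)=0$.

Suppose that the derivative of $\Delta_K^+$ at $\omega_0$ in the direction $c$ is zero. Work over $\mathbb C[t]/(t^2)$, with the character $\chi=\psi\cdot(1+tc)$. The matrix $\psi(M_+)$ has corank one and the determinant vanishes to first order. So its kernel vector lifts to a kernel vector of $\chi(M_+)$.

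This is a $\chi$-cocycle $\tilde f$ that vanishes on the $x_a^+$ and reduces to $\psi-1$. Then
$$(\chi-1)-\tilde f=tf,$$
where $f$ is a $\psi$-cocycle with $f(x_a^+)=c_a$. It follows that $f(x_a^-)=\zeta_ac_a$. The relation $x_1^-x_2^-x_3^-x_4^-=1$ gives $\sum\zeta_ac_a=0$.

So the kernel of the differential is contained in $E_K^+$. This is a proper subspace of $\Omega$, because the $\zeta_a$ are not all equal. Hence the differential is nonzero and has kernel $E_K^+$. Exchanging the two markings inverts the $\zeta_a$ and gives the statement for $\Delta_K^-$. ∎

**Lemma 5.3.** *The planes $E_K^+$ and $E_K^-$, for $K\in\mathcal B$, are pairwise distinct.*

*Proof.* Since $E_K^-=E_{-K}^+$, Lemma 5.1 reduces the claim to showing that $E_K^+$ determines $(u,v)$.

Suppose that $(\zeta_a)$ and $(\zeta'_a)$ define the same plane in $\Omega$. Then $\zeta'_a=s\zeta_a+t$ for some $s\ne0$ and $t$. At least three of the $\zeta_a$ are distinct. So this affine map preserves the unit circle, and $t=0$.

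Now $1=\zeta'_1\zeta'_2=s^2$. Since $\zeta_1$ and $\zeta_1'$ have odd order, $s=1$. ∎

**Lemma 5.4.** *The zero set of $\Delta_K^+$ contains no complex line through $\omega_0$.*

*Proof.* Suppose that $\Delta_K^+(\omega_0+tc)=0$ for all $t$, with $c\ne0$.

We may assume that $c$ is rational. To see this, write $\Delta_K^+(\omega_0+\eta)=\sum b_\xi e^{\eta(\xi)}$. The hypothesis says that the $b_\xi$ sum to zero on each level set of $c$. Choose a $\mathbb Q$-linear map $\phi:\mathbb C\to\mathbb Q$ with $\phi\circ c\ne0$. The level sets of $\phi\circ c$ are unions of level sets of $c$, so $\phi\circ c$ also satisfies the hypothesis.

By Lemma 5.2, $uc_1+\bar uc_2+vc_3+\bar vc_4=0$. By symmetry, assume $u\ne1$. Applying the automorphism that inverts $u$ and fixes $v$ gives $c_1=c_2$.

If $v\ne1$, we also get $c_3=c_4=-c_1$. Then $c_1(u+\bar u-v-\bar v)=0$, which forces $c=0$.

So $v=1$. Then $c_1(u+\bar u-2)=0$, and we may take $c=(0,0,1,-1)$.

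In this case $\tilde h'$ is null-homotopic in $Y$. Its preimage in $S^3$ is a link $\mathcal L$ of $p$ disjoint great circles. Any two of them have linking number $\pm1$.

By Hoste's formula [Ho], the coefficient of $z^{p-1}$ in the Conway polynomial of $\mathcal L$ is, up to sign, a sum over the trees whose vertices are its components. Each tree contributes the product of the linking numbers along its edges. There are $p^{p-2}$ trees, so the sum is odd. Hence the one-variable Alexander polynomial of $\mathcal L$ is nonzero.

The character $\chi=\chi_{\omega_0+tc}$ is trivial on $x_1^+$ and $x_2^+$, so it descends to $\pi_1(Y\setminus\tilde h')$. Its pullback sends each meridian of $\mathcal L$ to $e^t$. For generic $t$ we therefore have $e^t\ne1$ and $H^1(S^3\setminus\mathcal L;\chi)=0$. By transfer, $H^1(Y\setminus\tilde h';\chi)=0$.

A $\chi$-cocycle vanishing on all $x_a^+$ descends to $\pi_1(Y\setminus\tilde h')$, and so is a multiple of $\chi-1$. Its value on $x_3^+$ shows that it is zero. By (3), $\Delta_K^+(\omega_0+tc)\ne0$, a contradiction. ∎

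### 5.3 Proof of the theorems

For $K\in\mathcal B$, let $g_K\in\Gamma$ be the automorphism of §4. We verify the hypotheses of Theorem 3.3.

Near $\omega_0$, the zero set of $\Delta_K^+$ is a smooth complex surface with tangent plane $E_K^+$ at $\omega_0$. Let $H_K$ be a small connected neighbourhood of $\omega_0$ in this surface.

There are only countably many exponential polynomials with algebraic coefficients. Each one either vanishes on $H_K$ or has nowhere dense zero set there. By Baire's theorem, we can choose $\omega_K\in H_K$ with the following property.

> $(*)$ An exponential polynomial with algebraic coefficients that vanishes at $\omega_K$ vanishes on all of $H_K$.

**Conditions (b) and (c).** If a nonzero exponential polynomial vanishes on $H_K$, then the lowest homogeneous part of its Taylor series at $\omega_0$ vanishes on $E_K^+$. A nonzero polynomial vanishes on only finitely many planes in $\Omega$. So $(*)$ and Lemma 5.3 give (c).

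For $\Delta_{K'}^\pm$, the lowest part is a linear form with kernel $E_{K'}^\pm$. Thus $\Delta_K^+$ is the only one of these functions that vanishes at $\omega_K$. This gives (b).

It remains to show that the differential $\ell$ of $\Delta_K^+$ at $\omega_K$ is generic.

**Condition (G1).** Suppose that $\ell(c)=0$ for some nonzero $c\in\Omega$ with algebraic coordinates. By $(*)$, the directional derivative $\partial_c\Delta_K^+$ vanishes on $H_K$. So the constant vector field $c$ is tangent to $H_K$. Then $\Delta_K^+(\omega_0+tc)$ vanishes for small $t$, and hence for all $t$. This contradicts Lemma 5.4.

**Condition (G2).** Let $D$ be a degree-one leading term of an element of $\Gamma$. Since $\Lambda^3L_1\cong\mathbb Q$, the expression $Q(z)=z\wedge Dz$ is a rational quadratic form on $L_1$.

Elements of $\Gamma$ send each $x_a$ to a conjugate. Hence $D\mu_a\in[\mu_a,L_1]$, and $Q(\mu_a)=0$ for $a=1,\dots,4$. These four points are in general position in the projective plane, so the quadratic forms vanishing on them form a two-dimensional space. Writing $z=\sum z_a\mu_a$, we obtain
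$$Q=s(z_1-z_3)(z_2-z_4)+s'(z_1-z_4)(z_2-z_3),\qquad s,s'\in\mathbb Q.$$

Suppose $Q(\ell)=0$. Applying $Q$ to the differential of $\Delta_K^+$ gives an exponential polynomial with rational coefficients. By $(*)$, it vanishes at $\omega_0$. Lemma 5.2 then gives
$$s|u-v|^2+s'|u-\bar v|^2=0.$$
The automorphism that fixes $u$ and inverts $v$ exchanges the two positive numbers $|u-v|^2$ and $|u-\bar v|^2$. Adding the conjugate equation gives $s'=-s$. Therefore
$$Q=s(z_1-z_2)(z_3-z_4).$$
By (G1), neither linear factor vanishes at $\ell$. So $s=0$ and $Q=0$.

This says that the bilinear form $z\wedge Dz'$ is alternating. The derivations $D$ with this property form a three-dimensional space. It contains the three-dimensional space $\operatorname{ad}L_1$, so $D$ is inner. This proves (G2), and with it condition (a).

*Proof of Theorems A and C.* By Theorem 3.3,
$$\Gamma/\mathrm{Inn}=F(\mathcal B)*G'$$
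for some group $G'$, where the generator $K$ is the class of $g_K$. Compose the homomorphisms of Proposition 4.1 with the projection that kills $G'$. This gives homomorphisms from $\widetilde{\mathcal C}$ and from $\Theta$ to $F(\mathcal B)$, sending each $K\in\mathcal B$, or its theta-curve, to the corresponding generator. This proves Theorem A and the first statement of Theorem C.

A two-strand string link gives a theta-curve: cone off the endpoints at each end and add a third edge outside the cylinder. This defines a surjection $\mathcal C(2)\to\Theta$ that kills $\mathcal P(2)$; see [DF2, §4]. Forgetting strands gives a surjection $\mathcal C(n)\to\mathcal C(2)$ that sends pure braids to pure braids. The composite
$$\mathcal C(n)\to\mathcal C(2)\to\Theta\to F(\mathcal B)$$
proves the second statement. ∎
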